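\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Trapped or transient]{Trapped or Transient: The Ant Random Walk and\\ General Edge Reinforcement in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reinforced random walk, ant random walk, transience, Brownian limit}
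\subjclass[2020]{60K35, 60F17, 60G50}

\begin{abstract}
Consider a random walk on $\ZZ^d$ in which the weight of a directed edge is an arbitrary positive function of the sequence of its earlier crossings. We prove that, for $d$ large, the walk almost surely either has finite range or is transient. No monotonicity, growth or ellipticity condition is imposed. When the range is almost surely infinite, the rescaled path converges to Brownian motion up to time parametrisation. In particular, the Ant RW of Erhard, Franco and Reis with polynomial weights of exponent $\gamma$ is transient and Brownian in high dimensions for all $\gamma\le1$, whereas it is trapped for $\gamma>1$. On a finite graph without bridges we show that, for $0<\gamma\le1$, it selects a strongly connected orientation of the whole graph, and we identify its limiting current.
\end{abstract}

\maketitle

\section{Introduction}

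Army ants that lose their trail may end up following their own pheromone around a closed loop. Erhard, Franco and Reis \cite{EFR} modelled this \emph{ant mill} by a reinforced random walk, the \emph{Ant RW}, in which the weight of a directed edge depends on its net number of crossings. For exponential weights they proved that the walk is eventually trapped in a circuit, on finite graphs other than trees and on $\ZZ^d$, $d\ge2$. They asked what happens for polynomial weights of exponent $\gamma$, and they conjectured that on infinite graphs the only alternative to trapping is escape to infinity. Erhard and Reis \cite{ER} then proved trapping on finite graphs for $\gamma>1$. This paper is about what the walk does when it is not trapped.

The same question arises for all reinforced walks. Trapping is known under very general assumptions, see \cite{CoT,Davis}, but transience on $\ZZ^d$ has been proved one model at a time. For linear reinforcement it is due to Sabot \cite{Sabot} in the case of directed edges, and to Disertori, Sabot and Tarr\`es \cite{DST} for weakly reinforced undirected edges, both for $d\ge3$. These proofs rest on partial exchangeability, which the Ant RW does not have even for $\gamma=1$. Without exchangeability, Elboim and Kozma \cite{EK} proved that the once-reinforced walk with small reinforcement is transient and diffusive for $d\ge6$, building on a scheme of Elboim and Sly \cite{ES}. Collevecchio and Tarr\`es \cite{CT} extended this to $d\ge4$.

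Our main result, Theorem~\ref{thm:main}, treats every edge reinforcement rule at once. It says that in high dimensions trapping is the only obstruction to transience, and that a walk which is never trapped draws a Brownian curve. The dimension required depends only on the weights of edges that have been crossed a bounded number of times. Beyond that number the rule is arbitrary. For the polynomial Ant RW this gives a phase transition at $\gamma=1$, directly from Brownian behaviour to the ant mill. Theorem~\ref{thm:finite} describes the phase $\gamma\le1$ on finite graphs.

The main difficulty is that the weights are unbounded. One of the properties on which \cite{EK} relies is that the walk leaves a box quickly, whatever the environment inside it. Here a much visited region may hold the walk for an arbitrarily long time, or carry it along a prescribed route with probability arbitrarily close to one. We therefore make no estimate at all inside such regions, and prove instead that they do not percolate. From \cite{EK,ES} we borrow relaxed times and the comparison with a concatenation of independent walks. The idea of bounding the local volume of the range through a capacity comes from \cite{EK}. Generality has a price: unlike \cite{CT,EK}, we need a very large dimension and we do not identify the time scale.

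\textbf{Organization of the paper.}
Section~\ref{s:statements} contains the model, the results and an outline of the argument. Section~\ref{s:main} derives Theorem~\ref{thm:main} from a self-improving estimate, which is proved in Section~\ref{s:improve}. Finite graphs are treated in Section~\ref{s:finite}.

\section{Statements}\label{s:statements}

Let $G$ be a connected, locally finite graph. For a nearest neighbour path $(X_n)$ and $x\sim y$, let $h_n(x,y)$ be the word in the letters $+,-$ which lists, in order, the crossings of the edge $\{x,y\}$ up to time $n$. The letter $+$ stands for a step from $x$ to $y$, and $-$ for a step from $y$ to $x$. Let $w$ be any function from finite words to $(0,\infty)$, normalised by $w(\varnothing)=1$. The \emph{walk with weight function $w$} is defined by
\begin{equation}\label{eq:rule}
\PP(X_{n+1}=y\mid X_0,\dots,X_n)=\frac{w(h_n(X_n,y))}{\sum_{z\sim X_n}w(h_n(X_n,z))}\,,\qquad y\sim X_n\,.
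\end{equation}
On $\ZZ^d$ it starts at the origin. We write $\bar w(k)$ for the maximum of $w$ over words of length at most $k$.

If $w$ depends on the length of the word, we get the edge reinforced walk with an arbitrary weight sequence, attracting or repelling. If it depends on the number of letters $+$, we get reinforcement of directed edges with an arbitrary urn rule. For the Ant RW the weight is $W(c_n(x,y))$, where the \emph{crossing number} $c_n(x,y)$ is the number of letters $+$ minus the number of letters $-$. The polynomial weights proposed in \cite{EFR} are
\begin{equation}\label{eq:poly}
W(0)=1,\qquad W(k)=k^{\gamma},\qquad W(-k)=k^{-\gamma}\qquad(k\ge1).
\end{equation}

The distance between two curves is the infimum of their uniform distance over all increasing parametrisations.

\begin{theorem}\label{thm:main}
There is an absolute constant $L$ such that the following holds for the walk on $\ZZ^d$, for every weight function $w$ and every $d\ge L^3\,\bar w(L)$.
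\begin{enumerate}[a)]
\item Almost surely, either the range of $X$ is finite or $|X_n|\to\infty$.
\item Suppose that the range is almost surely infinite, which is the case if $\sum_k1/\bar w(k)=\infty$. Then, as $R\to\infty$, the curve $X/R$ stopped on leaving the unit ball converges in law to the curve of Brownian motion stopped on leaving the unit ball.
\end{enumerate}
\end{theorem}

Thus every walk whose weights grow at most linearly in the number of crossings is transient in high dimensions.

\begin{corollary}\label{cor:ant}
Consider the Ant RW with weights \eqref{eq:poly} on $\ZZ^d$, $d\ge L^4$. If $0<\gamma\le1$, it is almost surely transient and its rescaled curve converges to the Brownian one. If $\gamma>1$, it is almost surely trapped in a directed circuit.
\end{corollary}

The case $\gamma>1$ follows from \cite{EFR,ER} and is included for comparison.

On a finite graph the walk cannot escape, and for $\gamma\le1$ the mill spreads over the whole graph. Recall that a finite connected graph has a strongly connected orientation if and only if it has no bridge \cite{Robbins}.

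\begin{theorem}\label{thm:finite}
Consider the Ant RW with weights \eqref{eq:poly}, $0<\gamma\le1$, on a finite connected graph with at least one edge and no bridge.
\begin{enumerate}[a)]
\item Almost surely every crossing number tends to $+\infty$ or $-\infty$, and $\mc O=\{(x,y):c_n(x,y)\to+\infty\}$ is a strongly connected orientation. Every such orientation occurs with positive probability.
\item Almost surely $c_n(x,y)/n\to\nu(x)p(x,y)$ for all $(x,y)\in\mc O$, where $p$ is a transition matrix with support $\mc O$ and $\nu$ is its stationary law. For $\gamma<1$, $p$ is the simple random walk on $\mc O$. For $\gamma=1$, the law of $p$ given $\mc O$ has a density on the product of simplices of such matrices.
\end{enumerate}
\end{theorem}

The theorem includes the range $\gamma\le1/2$, where by \cite{ER} the crossing numbers need not become monotone.

\subsection{Idea of the proof of Theorem~\ref{thm:main}}
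We let the walk erase its memory with probability $\lambda$ at each step, and look for estimates that are uniform in $\lambda$. A time is \emph{relaxed} if from then on the walk has a good chance of moving forever as if it had no past. Suppose that, before reaching distance $R$, the walk is unlikely to travel a distance $R^\eps$ without meeting a relaxed time. Then it is close to a sum of independent symmetric pieces, and so it rarely hits a given distant point.

From this we deduce that a region can only be filled at the cost of many chances to leave it for good. Hence the range is sparse at large scales. An induction on scales then shows that the points near which the range is dense, or the local time is large, form only small clusters. Outside these clusters all times are relaxed. So we recover our assumption with better constants, and a continuity argument of the kind used with the lace expansion \cite{Slade} carries it from $\lambda=1$ to every $\lambda>0$. All horizons are distances, never numbers of steps, which is why long sojourns do no harm.

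\subsection{Open problems}
We expect the Ant RW with $\gamma\le1$ to be transient for all $d\ge3$. It would also be interesting to know when it is diffusive in its own time, which should require a tail bound on local times that our method does not give. Finally, we do not know for which $w$ the alternative in Theorem~\ref{thm:main}~a) obeys a zero--one law.

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}

Let $D=1603$, and let $\Gamma$ be the group of signed permutations of the coordinates of $\ZZ^D$. Define $c_0,b,\eps,K$ by
\[
c_0=|\Gamma|^{-300D},\qquad 2^{-b}=c_0/2,\qquad \eps=1/\lceil14(b+D)\rceil,\qquad K=b+D+5 .
\]
In Sections~\ref{s:main} and~\ref{s:improve}, $C$ and $c$ denote positive absolute constants, and ``large'' means larger than an absolute constant. The integer $L$ is chosen last, and the other constants do not depend on it.

\emph{Resets.} Fix $\lambda\in(0,1]$. After each step, independently with probability $\lambda$, we \emph{reset} all words to the empty word. Until Section~\ref{s:conclusion}, and again in Section~\ref{s:improve}, $X$ is this modified walk and $(\mc G_n)$ is its filtration, resets included. Its \emph{state} is the family of current words, seen from the current position. A walk is \emph{fresh} if it starts with all words empty, as $X$ does.

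\emph{Projection.} Form $D$ disjoint groups of $\lfloor d/D\rfloor$ coordinates, and let $\pi:\ZZ^d\to\ZZ^D$ add up the coordinates in each group. Put $Z=\pi X$. The steps of $Z$ have length $0$ or $1$, and its law is invariant under $\Gamma$. We write $B(x,r)$ for the open Euclidean ball in $\ZZ^D$, $B(r)=B(0,r)$, and $Z(I)=\{Z_n:n\in I\}$. The exit time $\tau_R$ of $Z$ from $B(R)$ is almost surely finite because of the resets.

The assumption $d\ge L^3\bar w(L)$ is used through three facts.
\begin{enumerate}[(F1)]
\item If the words on the edges at the current vertex have total length at most $L$, the next step is within $L^{-2}$ of uniform in total variation. Indeed, at least $2d-L$ edges have probability at least $1/(2d+L\bar w(L))$ each.
\item Consequently, the first $L$ steps of $Z$ are within $2/L$ of those of simple random walk on $\ZZ^D$ in total variation.
\item Suppose that $Z$ visits $x$ for the first time at time $n$. Let $F$ be a set of paths from $x$ which avoid $Z[0,n]$ at all positive times. Then $\PP(Z_{n+\cdot}\in F\mid\mc G_n)\ge\frac12\PP(x+Z\in F)$. Indeed, each uncrossed edge at $X_n$ has probability at least $1/(4d)$, and along such paths all later transition probabilities are those of a fresh walk.
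\end{enumerate}

Let $Y$ be a fresh walk. A walk started from a state $\xi$ is \emph{guided by $Y$} if it uses the same resets as $Y$, and each of its steps is drawn, given the step of $Y$, from a maximal coupling of the two one-step laws. The two walks \emph{separate} when their steps first differ.

\begin{definition}
A state is $\eta$-relaxed if the walk started from it and guided by a fresh walk separates from its guide with probability at most $\eta$. A time is $\eta$-relaxed if the state at that time is.
\end{definition}

Let $\mc U(\eta,R)$ be the event that $[0,\tau_R]$ contains an interval $I$ with no $\eta$-relaxed time and with $\diam Z(I)\ge R^\eps$. The estimate we aim at is
\begin{equation}\label{H}\tag{H}
\PP\big(\mc U(\tfrac13,R)\big)\le R^{-K}\qquad\text{for all }R\ge1 .
\end{equation}

\begin{proposition}\label{prop:improve}
Let $L$ be large. For every $\lambda\in(0,1]$, \eqref{H} implies that $\PP(\mc U(\frac14,R))\le\frac12R^{-K}$ for all $R\ge1$.
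\end{proposition}

The proposition is proved in Section~\ref{s:improve}. In the rest of this section we derive the theorem from it.

\begin{lemma}\label{lem:boot}
\eqref{H} holds for every $\lambda\in(0,1]$.
\end{lemma}

\begin{proof}
For $\lambda=1$ the state is always empty, so \eqref{H} holds. Fix $\lambda_0>0$ and consider $\lambda\in[\lambda_0,1]$.

The positions of $Z$ at the resets form a symmetric random walk. Its steps have variance bounded below and fourth moment bounded above in terms of $\lambda_0$. Hence the expected number of resets before $\tau_R$ is $O(R^2)$. On $\mc U(\frac13,R)$, one of these resets, or time $0$, is followed by at least $R^\eps$ steps without a reset. So there is $R_0=R_0(\lambda_0)$ such that the inequality in \eqref{H} holds for all $R\ge R_0$.

Separation is impossible after a reset. The separation probability of a state is therefore $\sum_{k\ge1}(1-\lambda)^{k-1}s_k$, where the $s_k\ge0$ do not depend on $\lambda$ and $\sum_k s_k\le1$. This is a $\lambda_0^{-1}$-Lipschitz function of $\lambda$. Moreover, by Scheff\'e's lemma, the law of the path and its resets up to time $\tau_{R_0}$ is continuous in total variation on $[\lambda_0,1]$, hence uniformly continuous. So there is $\iota>0$ such that the conclusion of Proposition~\ref{prop:improve} at $\lambda$ implies \eqref{H} at every $\lambda'\in[\lambda_0,1]$ with $|\lambda'-\lambda|\le\iota$. Finitely many such steps lead from $1$ to $\lambda_0$.
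\end{proof}

\subsection{Comparison with independent blocks}\label{s:blocks}
This subsection assumes only \eqref{H}, so it can be used in Section~\ref{s:improve}.

Let $r\ge1$ and $n\ge0$. An \emph{$(r,n)$-block walk} is a fresh walk $X'$ with additional \emph{forced} resets at times $t_1<\dots<t_n$. Here $t_0=0$, and $t_i$ is the first time after $t_{i-1}$ at which $Z'=\pi X'$ is at distance at least $r$ from $Z'_{t_{i-1}}$. For $n=0$ this is just a fresh walk. The points $S_i=Z'_{t_i}$ form a random walk with independent, identically distributed, $\Gamma$-invariant steps of length between $r$ and $r+1$. Such a step is centred, and its covariance is a multiple of the identity. Hence, for $\Lambda\ge1$,
\begin{align}
\PP\big(S_0,\dots,S_n\in B(\Lambda r)\big)&\le2e^{-cn/\Lambda^2},\label{eq:Sexit}\\
\PP\big(|S_i-z|\le3r\text{ for some }i\big)&\le C(r/|z|)^{D-3}.\label{eq:Shit}
\end{align}
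The first bound holds because $|S_i|^2-ir^2$ is a submartingale, so that the mean exit time is at most $(\Lambda+2)^2$ from any starting point. The second holds because, by Taylor's formula, $|x-z|^{3-D}$ is superharmonic for $S$ outside $B(z,Cr)$.

Two paths from the origin are \emph{$\delta$-close up to radius $R$} if they can be traversed simultaneously, each being allowed to pause, at mutual distance at most $\delta$ until both have left $B(R)$.

\begin{lemma}\label{lem:couple}
Let $R$ be large, let $(n+1)R^{2\eps}\le R$, and let $\sigma\le\tau_R$ be a stopping time. Then $X$ can be coupled with an $(r,n)$-block walk $X'$, independent of $\mc G_\sigma$, so that $Z_{\sigma+\cdot}-Z_\sigma$ and $Z'$ are $(n+1)R^{2\eps}$-close up to radius $R$ with probability at least $1-C(n+1)R^{-K}$.
\end{lemma}

\begin{proof}
From time $\sigma$ we proceed in rounds. In each round we first run $X$ alone until its state is $\frac13$-relaxed, and then do the same for $X'$. After that, both walks are guided by one new fresh walk, until one of them separates from it or a forced reset occurs. Every step of either walk has the correct conditional law given all that was sampled before. So this is a coupling, and $X'$ is independent of $\mc G_\sigma$.

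Given the past, a round ends by a separation with probability at most $\frac23$. At most $n+1$ rounds do not end in this way, counting a last round that goes on forever. With $J=\lceil R^{\eps/2}\rceil$, there are thus at most $(n+1)J$ rounds, except with probability $(n+1)(2/3)^J$.

The forced resets cut $X'$ into $n+1$ initial segments of fresh walks. We discard the event $\mc U(\frac13,5R)$ for these walks and for $X$, at a cost of at most $(n+2)R^{-K}$. As long as the two paths are within distance $R$ and one of them has not left $B(R)$, none of these walks has reached distance $5R$ from its starting point. A walk running alone then moves by at most $(5R)^\eps+1$, and a separation changes the difference of the paths by at most $2$. So the difference stays below $(n+1)J(2(5R)^\eps+4)\le(n+1)R^{2\eps}$.
\end{proof}

\begin{lemma}\label{lem:hit}
For all $R\ge1$ and $z\in\ZZ^D$,
\begin{equation}\label{eq:hit}
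\PP(Z_k=z\text{ for some }k\ge\tau_R)\le C(R\vee|z|)^{-400}.
\end{equation}
\end{lemma}

\begin{proof}
The point $z$ cannot be visited before $\tau_{|z|}$. By summing over dyadic scales, it is therefore enough to bound by $CR^{-400}$ the probability of a visit during $[\tau_R,\tau_{2R}]$, for large $R$. Apply Lemma~\ref{lem:couple} with $\sigma=0$, radius $3R$, $r=R^{3/4}$ and $n=\lfloor R^{3/5}\rfloor$, and use \eqref{eq:Sexit}. Except with probability $CR^{1-K}$, the two paths are $r$-close and $S$ leaves $B(3R)$ within $n$ steps. A visit to $z$ then gives $i\le j\le n$ with $|S_i|\ge R-3r$ and $|S_j-z|\le3r$.

If $|z|\ge R/2$, apply \eqref{eq:Shit} at time $0$. Otherwise apply it at the first $i$ with $|S_i|\ge R-3r$. In both cases the bound is $C(r/R)^{D-3}=CR^{-400}$.
\end{proof}

We record two consequences. First, for $u\ge1$,
\begin{equation}\label{eq:return}
\PP(Z_k\in B(u)\text{ for some }k\ge\tau_R)\le Cu^DR^{-400},
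\end{equation}
and the right side is $Cu^{-397}$ when $R=u^5$. Second, suppose that $|A\cap B(x,u)|\le Mu^{150}$ for all $u\ge R$, and let $1\le s\le R$. Summing over dyadic shells gives
\begin{equation}\label{eq:far}
\PP\big(\dist(x+Z_k,A)\le s\text{ for some }k\ge\tau_R\big)\le CMs^DR^{-250}.
\end{equation}

\subsection{Removing the resets}\label{s:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
a) By Lemma~\ref{lem:boot}, \eqref{eq:hit} holds for every $\lambda>0$. The event in \eqref{eq:hit} is an increasing union of events that depend on finitely many steps. Letting $\lambda\to0$, we obtain \eqref{eq:hit} for the original walk \eqref{eq:rule}. Now let $R\to\infty$. Almost surely, if $\pi X$ is unbounded then it visits each point finitely often.

By symmetry the same is true of $\pi gX$ for every signed permutation $g$ of the coordinates of $\ZZ^d$. The formula $\|x\|=\max_g|\pi gx|$ defines a norm, since any coordinate of $x$ can be recovered by moving it into a group and changing its sign. If $X$ is unbounded, then so is some $\pi gX$, and hence $|X_n|\to\infty$.

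b) Suppose first that $\sum_k1/\bar w(k)=\infty$. If the range is finite, some vertex $x$ is visited infinitely often and some neighbour $y$ of $x$ is not. The weight of $(x,y)$ is then eventually a constant $a>0$. At the $k$th visit to $x$ the words at $x$ have length at most $2k$, so for large $k$ the step to $y$ has probability at least $a/(2d\,\bar w(2k))$. These numbers have an infinite sum. By the conditional Borel--Cantelli lemma, the range is almost surely infinite.

Now suppose only that the range is almost surely infinite. The exit time of the original walk from the ball of radius $R$ is then finite. So we can choose $\lambda=\lambda(R)$ such that a reset before that time has probability at most $1/R$, and it is enough to treat the walk with these resets.

By symmetry \eqref{H} holds for each $\pi gX$. By a union bound it holds for $X$ itself in the norm $\|\cdot\|$, up to a factor depending on $d$. The proof of Lemma~\ref{lem:couple} therefore applies to $X$ in this norm, with constants that depend on $d$ but not on $\lambda$. Take $r=R^{3/4}$ and $n=\lfloor R^{3/5}\rfloor$. With probability tending to one, $X/R$ is $o(1)$-close up to Euclidean radius $2$ to $S/R$, where $S$ is a random walk on $\ZZ^d$ whose steps have length of order $r$ and are invariant under signed permutations. By Donsker's theorem for triangular arrays, $S/R$ converges to Brownian motion after a linear change of time. Brownian motion leaves the closed unit ball immediately after hitting its boundary, so the stopped curves converge too.
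\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ant}]
For $\gamma\le1$ we have $\bar w(k)\le k$ for $k\ge1$, and Theorem~\ref{thm:main} applies. For $\gamma>1$ we follow \cite[Section 4]{EFR}. On first leaving $[-3k,3k]^d$, the walk goes forever around an untouched unit square with conditional probability at least $\prod_{j\ge0}(1+2d/W(j))^{-4}>0$. So it is almost surely bounded, and it coincides with the Ant RW on a sufficiently large box. By \cite[Theorem 1.2]{ER}, on a finite graph with at least two circuits the Ant RW with $W(k)=k^p$, $W(-k)=k^q$ and $p>1+\max\{q,0\}$ is almost surely trapped in a circuit. We take $p=\gamma$ and $q=-\gamma$.
\end{proof}

\section{Proof of Proposition~\ref{prop:improve}}\label{s:improve}

Throughout this section $\lambda$ is fixed and \eqref{H} is assumed. We begin with a geometric criterion for a time to be relaxed.

\begin{lemma}\label{lem:criterion}
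Let $\rho$ be large, and let $L$ be large in terms of $\rho$. Suppose that $|Z[0,n]\cap B(Z_n,u)|\le2u^{150}$ for all $u\ge\rho$, and that $Z_k\in B(Z_n,\rho)$ for at most $L/4$ times $k\le n$. Then $n$ is $\frac14$-relaxed.
\end{lemma}

\begin{proof}
Start the guide at $X_n$. By \eqref{eq:far}, \eqref{eq:return} and (F2), with probability at least $\frac78$ its projection avoids $Z[0,n]\setminus B(Z_n,\rho)$, leaves $B(Z_n,\rho^5)$ within $L/2$ steps, and never returns to $B(Z_n,\rho)$ afterwards.

Before separation, the two one-step laws can differ only at a vertex of $X[0,n]$. On the event above, such vertices are met only in the first $L/2$ steps, and they project into $B(Z_n,\rho)$. In that situation the words at the current vertex have total length at most $2\cdot L/4+L/2=L$. By (F1), the probability of separating at such a step is at most $2L^{-2}$. So the separation probability is at most $\frac18+\frac1L$.
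\end{proof}

Fix a large $\rho$.

\begin{definition}
A point $y\in\ZZ^D$ is light for a set of times $I\subset\NN$ if
\[
|Z(I)\cap B(y,u)|\le u^{32}\ \text{ for all }u\ge\rho^3
\quad\text{and}\quad
\#\{n\in I:Z_n\in B(y,\rho)\}\le L/8 .
\]
Otherwise it is heavy for $I$. An $\ell$-chain for $I$ is a nearest neighbour path of points that are heavy for $I$, whose endpoints are at distance at least $\ell$.
\end{definition}

A point that is heavy for $I$ is heavy for every larger set, and also for some finite subset of $I$. Put $\ell_k=\exp(6^k\rho^2)$ and $K'=6(K+D+1)/\eps$.

\begin{lemma}\label{lem:chain}
Let $\rho$ be large, and let $L$ be large in terms of $\rho$. For all $k\ge0$ and $z\in\ZZ^D$,
\[
\PP(\text{an $\ell_k$-chain for $\NN$ starts at }z)\le\ell_k^{-K'} .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
If $Z_n$ is light for $\NN$, then $n$ is $\frac14$-relaxed by Lemma~\ref{lem:criterion}, because $(u\vee\rho^3)^{32}\le u^{96}$ for $u\ge\rho$. So on $\mc U(\frac14,R)$ an $R^\eps$-chain for $\NN$ starts in $B(R+1)$. If $\ell_k\le R^\eps<\ell_k^6$, this has probability at most $CR^{D-\eps K'/6}=CR^{-K-1}$. This proves the claim for $R\ge R_1$, where $R_1$ depends only on $\rho$.

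For $R\le R_1$, use Lemma~\ref{lem:criterion} with $\rho$ replaced by $\rho\vee|B(R_1+1)|$. It shows that all times up to $\tau_{R_1}\wedge(L/8)$ are $\frac14$-relaxed. By (F2), $\PP(\tau_{R_1}>L/8)\le\frac12R_1^{-K}$ when $L$ is large.
\end{proof}

It remains to prove Lemma~\ref{lem:chain}. We first bound from below the probability of escaping from a set.

\subsection{Escape probabilities}

\begin{lemma}\label{lem:pieces}
For large $R$, with probability at least $1-CR^{4-K}$, the interval $[0,\tau_R]$ can be cut into at most $R^3$ intervals on each of which $Z$ has diameter at most $3R^{6\eps}$. In that case $|Z[0,\tau_R]|\le R^4$.
\end{lemma}

\begin{proof}
Let $r_j=R^{j\eps}$, and call $[0,\tau_R]$ the interval of level $1/\eps$. For $j=1/\eps-1,\dots,6$, cut each interval of level $j+1$ whenever $Z$ reaches distance $r_j$ from its position at the previous cut. This gives the intervals of level $j$.

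An interval of level $j+1$ begins at a stopping time $\sigma\le\tau_R$, and during it $Z$ stays within $r_{j+1}+1$ of $Z_\sigma$. Apply Lemma~\ref{lem:couple} at $\sigma$ with radius $3R$, $r=r_j/10$ and $n=\lfloor R^{3\eps}\rfloor-1$, and use \eqref{eq:Sexit}. Except with probability $CR^{1-K}$, the paths are $r$-close and $S$ leaves $B(2r_{j+1})$ within $n$ steps. The interval is then matched with a part of $[0,t_n)$. Each of its subintervals but the last is matched with a stretch of $Z'$ of displacement at least $8r$, and such a stretch has some $t_i$ in its interior. So there are at most $R^{3\eps}$ subintervals.

A union bound over at most $R^3$ stopping times at each level proves the first claim. The second follows because $6\eps D<1$.
\end{proof}

\begin{lemma}\label{lem:cone}
For a unit vector $v\in\mathbb R^D$, let $p(t)$ be the probability that $Z$ reaches $B(tv,t/8)$ and lies in $B(tv,t)$ at all positive times until then. There is an absolute constant $t_*$ such that, if $L$ is large, $p(t)\ge t^{-b}$ for all $t\ge t_*$ and all $v$.
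\end{lemma}

\begin{proof}
Let $r=t/(100\sqrt D)\ge1$, let $\zeta$ be a step of $S$, and let $e$ be a unit vector. The average of $(g\zeta\cdot e)^2$ over $g\in\Gamma$ is $|\zeta|^2/D$. Hence $\zeta\cdot e\ge r/\sqrt D$ with probability at least $1/|\Gamma|$. If $e$ points to a target at distance at least $4\sqrt D\,r=t/25$, such a step reduces the distance to the target by at least $r/(2\sqrt D)$. So, from any point of $B(tv,t/8)$, with probability at least $c_0$ the walk $S$ enters $B(2tv,t/25)$ within $300D$ steps without leaving $B(2tv,9t/8)$.

Apply Lemma~\ref{lem:couple} with $n=300D$ and radius $4t$, at the time when the event defining $p(t)$ is decided. For large $t$ the coupled paths are $r$-close. Since $B(tv,t)\subset B(2tv,2t)$, we get
\begin{equation}\label{eq:cone}
p(2t)\ge c_0\,p(t)-Ct^{-K}.
\end{equation}

For simple random walk on $\ZZ^D$, \eqref{eq:cone} holds without the error term for all $t\ge100\sqrt D$. The same choice of steps with $r=1$ bounds its $p(t)$ from below on $[100\sqrt D,200\sqrt D]$. So for that walk $p(t)\ge ct^{1-b}$. Choose a large $t_*$ such that $ct^{1-b}\ge2t^{-b}$ and $Ct^{-K}\le\frac12c_0t^{-b}$ for $t\ge t_*$. By (F2), our walk satisfies $p(t)\ge t^{-b}$ on $[t_*,2t_*]$ when $L$ is large. Since $c_0/2=2^{-b}$, \eqref{eq:cone} carries this bound from $t$ to $2t$.
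\end{proof}

For a finite set $A\subset\ZZ^D$ and $a\in A$, let
\[
e_A(a)=\PP(a+Z_n\notin A\text{ for all }n\ge1).
\]
This quantity decreases when $A$ grows.

\begin{lemma}\label{lem:cap}
Let $t$ be large, and suppose that $|A\cap B(y,u)|\le u^{150}$ for all $u\ge3t$. Then
\[
\sum_{a\in A\cap B(y,3t)}e_A(a)\ge t^{-4}\,|A\cap B(y,t)| .
\]
\end{lemma}

\begin{proof}
We may assume that $N=|A\cap B(y,t)|\ge1$. Put $s=t^{7\eps}$, so that $s^{b+D}\le t^{1/2}$. By \eqref{eq:far}, for every $x\in B(y,3t)$,
\begin{equation}\label{eq:capfar}
\PP\big(\dist(x+Z_n,A)\le10s\text{ for some }n\ge\tau_{t/2}\big)\le Ct^{-249}.
\end{equation}
Define
\begin{align*}
\Sigma&=\{z\in B(y,2t):10s\le\dist(z,A)\le12s\},\\
f(z)&=\PP\big(\dist(z+Z_n,A)\ge8s\text{ for all }n\le\tau_t\big).
\end{align*}
Assign to each $z\in\Sigma$ a nearest point $a(z)$ of $A$. It lies in $B(y,3t)$, and each point is used at most $(25s)^D$ times. In particular $|\Sigma|\le Ct^{151}$.

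\emph{Step 1: a last exit decomposition.} Let $\sigma_0=0$, and let $\sigma_i$ be the first time after $\sigma_{i-1}$ at which $Z$ is at distance at least $s$ from $Z_{\sigma_{i-1}}$. Fix $x\in A\cap B(y,t)$. By Lemma~\ref{lem:pieces}, with probability at least $\frac12$ there are at most $t^3$ indices $i\ge1$ with $\sigma_i\le\tau_t$, and the event in \eqref{eq:capfar} does not occur. In that case let $i-1$ be the last index with $\dist(x+Z_{\sigma_{i-1}},A)<10s$. Then $\sigma_{i-1}<\tau_{t/2}$, so $\sigma_i\le\tau_t$ and $i\le t^3$. Moreover $z=x+Z_{\sigma_i}$ lies in $\Sigma$, and from time $\sigma_i$ on the path $x+Z$ stays at distance at least $9s$ from $A$. For a fixed path and a fixed $i$, the map $x\mapsto z$ is injective. Summing over $x$ gives
\[
\frac N2\le\sum_{1\le i\le t^3}\ \sum_{z\in\Sigma}\PP\big(\sigma_i\le\tau_t,\ \dist(z+Z_n-Z_{\sigma_i},A)\ge9s\text{ for all }n\ge\sigma_i\big).
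\]
By Lemma~\ref{lem:couple} with no forced resets, applied at $\sigma_i\wedge\tau_t$, each term is at most $f(z)+Ct^{-K}$. Hence $\sum_{z\in\Sigma}f(z)\ge\frac14t^{-3}N$.

\emph{Step 2: from $A$ to $\Sigma$.} Let $z\in\Sigma$ and $a=a(z)$. The open ball $B(z,|z-a|)$ does not meet $A$. By Lemma~\ref{lem:cone}, with probability at least $(12s)^{-b}$ the path $a+Z$ stays in this ball at positive times until it reaches $B(z,|z-a|/8)\subset B(z,2s)$. At that time we couple it with an independent fresh walk by Lemma~\ref{lem:couple}, with radius $t$. If the coupling succeeds and the fresh walk realises the event defining $f(z)$, then $a+Z$ avoids $A$ until time $\tau_{t/2}$. Together with \eqref{eq:capfar} this gives
\[
e_A(a(z))\ge(12s)^{-b}f(z)-Ct^{-249}.
\]
Summing over $z\in\Sigma$, we see that the sum in the statement is at least $cs^{-b-D}t^{-3}N-Ct^{-98}$. This exceeds $t^{-4}N$.
\end{proof}

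\subsection{The range is sparse}

\begin{lemma}\label{lem:sparse}
For large $t$ and every $y\in\ZZ^D$,
\[
\PP\big(|Z(\NN)\cap B(y,u)|>u^{32}\text{ for some }u\ge t\big)\le2e^{-t}.
\]
\end{lemma}

\begin{proof}
On this event there is a first time $T$ at which $A=Z[0,T]$ has $u^{31}$ points in $B(y,u)$ for some power of three $u\ge t$. Since $T$ is the first such time, $|A\cap B(y,u')|\le(3u')^{31}$ for all $u'\ge u$. Lemma~\ref{lem:cap} shows that the sum of $e_A$ over $A\cap B(y,3u)$ is at least $u^{27}$. The points with $e_A<u^{-5}$ contribute at most $Cu^{26}$. So at least $u^{27}/2$ points of $A\cap B(y,3u)$ have $e_A\ge u^{-5}$.

For fixed $u$, call $n$ \emph{exposed} if it is the time of the first visit to a point of $B(y,3u)$ and $e_{Z[0,n]}(Z_n)\ge u^{-5}$. This is determined by $\mc G_n$. By monotonicity of $e_A$, we have just found at least $u^{27}/2$ exposed times.

By Lemma~\ref{lem:pieces} and \eqref{eq:return}, both with $R=u^5$, the projection of a fresh walk visits more than $u^{20}$ points of $B(6u)$ with probability at most $u^{-5}/2$. So by (F3), given the past at an exposed time, with probability at least $u^{-5}/4$ there are fewer than $u^{20}$ later exposed times. The probability of having more than $ku^{20}$ exposed times is therefore at most $(1-u^{-5}/4)^k$. For $k=\lfloor u^7/4\rfloor$ this is less than $e^{-u}$. It remains to sum over $u$.
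\end{proof}

\subsection{Proof of Lemma~\ref{lem:chain}}
We use induction on $k$. For $k=0$ it is enough to bound the probability that $z$ is heavy. By Lemma~\ref{lem:sparse} and \eqref{eq:return}, for any $R\ge|B(\rho)|$ this is at most
\[
2e^{-\rho^3}+C\rho^DR^{-400}+\PP(\tau_R>L/8),
\]
since by \eqref{eq:hit} the bound \eqref{eq:return} holds for balls with any centre. Choosing first $\rho$, then $R$, and then $L$ large, we make the sum smaller than $e^{-K'\rho^2}=\ell_0^{-K'}$.

Assume the bound for $\ell=\ell_k$ and all starting points. Fix $z$, and put
\[
Q=B(z,\ell^6),\qquad u_0=\ell^{1/10}.
\]
Let $\mc S$ be the event that $|Z(\NN)\cap B(y,u)|\le u^{32}$ for all $y\in Q$ and $u\ge u_0$. By Lemma~\ref{lem:sparse},
\begin{equation}\label{eq:S}
\PP(\mc S^c)\le C\ell^{6D}e^{-u_0}.
\end{equation}

For $n\ge0$ let $I_n=\{m\ge n:Z_m\notin B(Z_n,\ell)\}$, and let $E_n$ be the event that
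\begin{equation}\label{eq:E}
\text{no $\ell$-chain for $I_n$ starts in $Q$,}\quad\text{and}\quad\dist\big(Z(I_n),Z[0,n]\big)>3u_0 .
\end{equation}
We call $n$ an \emph{opportunity} if $\PP(E_n\mid\mc G_n)\ge1/\ell$. By the induction hypothesis, time $0$ is an opportunity.

We will use the following estimate. Let $A$ be a set with $|A\cap B(y,u)|\le u^{32}$ for all $u\ge u_0$, and let $|x-y|\le3u_0$. Call a path from $x$ \emph{clean for $A$} if it produces no $\ell$-chain starting in $Q$, and stays at distance more than $3u_0$ from $A$ once it has left $B(x,\ell/2)$. By the induction hypothesis and \eqref{eq:far},
\begin{equation}\label{eq:clean}
\PP(x+Z\text{ is not clean for }A)\le|Q|\,\ell^{-K'}+Cu_0^D\ell^{-250}\le1/\ell .
\end{equation}

\medskip
\emph{Step 1: the walk cannot reach a light point without an opportunity.} We claim that the following holds on $\mc S$. Let $n_0<n$, and suppose that $y=Z_n$ lies in $Q$, is light for $[0,n_0]$, and satisfies $|y-Z_{n_0}|\ge\rho$. Then there is an opportunity in $(n_0,n]$.

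Let $m$ be the first time after $n_0$ at which $Z$ is in $B(y,\rho)$, and let $A=Z[0,m]$. There are two cases.

\textbf{(1)} $|A\cap B(y,u)|\le u^{150}$ for all $u\ge\rho$. Join $Z_m$ to $y$ by a path of length at most $D\rho$ inside $B(y,\rho)$. If $Z$ follows this path, its total time in $B(y,\rho)$ stays below $L/8+D\rho+1\le L/4$. By (F1), it follows the path with conditional probability at least $(4D)^{-D\rho}$. By Lemma~\ref{lem:criterion}, the time of arrival is $\frac14$-relaxed. By \eqref{eq:clean}, the remaining path is then clean for $A$ with probability at least $\frac34-\frac1\ell\ge\frac12$, and in that case $E_m$ occurs. Since $\ell\ge e^{\rho^2}$, we have $\frac12(4D)^{-D\rho}\ge1/\ell$. So $m$ is an opportunity.

\textbf{(2)} Otherwise, the set of $u\ge\rho$ with $|A\cap B(y,u)|>u^{150}$ is not empty, and on $\mc S$ it is bounded by $u_0$. Choose $t$ in this set with $3t$ larger than its supremum. By Lemma~\ref{lem:cap}, the sum of $e_A$ over $A\cap B(y,3t)$ is at least $t^{146}$. The sum has at most $(3t)^{150}$ terms. Since $y$ is light for $[0,n_0]$, at most $(3t)^{96}$ of them come from $Z[0,n_0]$. So some $a\in B(y,3t)$, first visited at a time $m'\in(n_0,m]$, satisfies
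\[
e_{Z[0,m']}(a)\ge e_A(a)\ge t^{-5}\ge\ell^{-1/2}.
\]
By (F3) and \eqref{eq:clean}, $\PP(E_{m'}\mid\mc G_{m'})\ge\frac12(\ell^{-1/2}-\ell^{-1})\ge1/\ell$. So $m'$ is an opportunity.

\medskip
\emph{Step 2: trials.} Let $\sigma_1=0$. Let $T_j$ be the first time $T$ at which \eqref{eq:E}, with $n=\sigma_j$, fails for $I_{\sigma_j}\cap[0,T]$ in place of $I_{\sigma_j}$. Let $\sigma_{j+1}$ be the first opportunity at or after $T_j$. These are stopping times, possibly infinite, and $T_j=\infty$ on $E_{\sigma_j}$. With $J=\lceil\ell^2\rceil$ we get
\begin{equation}\label{eq:J}
\PP(\sigma_{J+1}<\infty)\le(1-1/\ell)^J\le e^{-\ell}.
\end{equation}
The bounds \eqref{eq:S} and \eqref{eq:J} add up to less than $\ell^{-6K'}$. So it suffices to show that on $\mc S\cap\{\sigma_{J+1}=\infty\}$ no $\ell^6$-chain for $\NN$ starts at $z$. The rest of the argument is deterministic.

Put $I^j=I_{\sigma_j}\cap[0,T_j)$. No $\ell$-chain for $I^j$ starts in $Q$, and the sets $Z(I^j)$ are at mutual distances larger than $3u_0$. Let $F$ consist of the complement of $Q$ and of the at most $2J$ points $Z_{\sigma_j}$, $Z_{T_j}$ with finite time index. A time $m\notin\bigcup_jI^j$ either satisfies $\dist(Z_m,F)<\ell$ or belongs to a \emph{waiting period} $[T_j,\sigma_{j+1})$.

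\medskip
\emph{Step 3: chains stay near $F$.} Let $\delta\ge\ell$, and let $I\subset\NN$ be such that $\dist(Z_m,F)\le\delta$ for all $m\in I\setminus\bigcup_jI^j$. We claim that no $\ell$-chain for $I$ starts at distance $\delta+2\ell$ or more from $F$.

Suppose that one does, and stop it when it first reaches distance $\ell$ from its start. Let $y$ be one of its points. Then $y\in Q$, and $B(y,u_0)$ is at distance more than $\delta$ from $F$. So all visits to $B(y,u_0)$ at times in $I$ belong to $\bigcup_jI^j$, and in fact to a single $I^j$. On $\mc S$, the inequality that makes $y$ heavy concerns a ball of radius at most $u_0$. Hence there is such a visit, and $y$ is heavy for that $I^j$. Neighbouring points of the chain give the same $j$, since $2u_0+1<3u_0$. We have found an $\ell$-chain for $I^j$ starting in $Q$, which is impossible.

\medskip
\emph{Step 4: waiting periods stay near $F$.} We show by induction on $j$ that $\dist(Z_m,F)\le(2j+1)\ell$ throughout the $j$th waiting period. By the claim for the earlier periods, Step 3 applies to $I=[0,T_j]$ with $\delta=(2j-1)\ell$.

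Suppose that during the $j$th waiting period $Z$ reaches a point $x$ with $\dist(x,F)>(2j+1)\ell$. Follow $Z$ backwards from $x$ until it is at distance at least $\ell$ from $x$. This happens within the waiting period, because $Z_{T_j}\in F$. All the points met on the way lie in $Q$, at distance at least $\rho$ from $Z_{T_j}$. A waiting period contains no opportunity, so by Step 1 they are all heavy for $[0,T_j]$. They form an $\ell$-chain starting at $x$, which contradicts Step 3.

\medskip
\emph{Conclusion.} By Step 4 we may apply Step 3 to $I=\NN$ with $\delta=(2J+1)\ell$. So every $\ell$-chain for $\NN$ starts within distance $3\ell^3$ of $F$. Suppose that an $\ell^6$-chain starts at $z$. For each integer $0\le i\le\ell^6/2$ it contains a point whose distance from $z$ lies in $[i,i+1)$. Each of these points is the start of an $\ell$-chain, and is at distance more than $3\ell^3$ from the complement of $Q$. So each is within $3\ell^3$ of one of the other points of $F$. This accounts for at most $2J(6\ell^3+2)<\ell^6/2$ values of $i$, a contradiction. \qed

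\section{Proof of Theorem~\ref{thm:finite}}\label{s:finite}

In the spirit of Rubin's construction \cite{Davis} we pass to continuous time, and let the walk jump from $x$ to $y$ at rate $W(c_t(x,y))$. The rates grow at most linearly, so there is no explosion, and the jump chain is the Ant RW. Let $T_t(x)$ be the time spent at $x$ up to time $t$. Constants may now depend on the graph and on $\gamma$.

For a set $S$ of vertices, let $\partial S$ be the set of directed edges leaving $S$. The \emph{flux} $\sum_{e\in\partial S}c_t(e)$ always lies in $\{-1,0,1\}$. The next lemma shows that this balance forces the walk to spend time everywhere, however large the crossing numbers are.

\begin{lemma}\label{lem:harnack}
Let $G$ be a finite connected graph, let $m\ge1$, and let $a$ be large. There is $\delta=\delta(G,m,a)>0$ with the following property. If the walk starts at any vertex, from any antisymmetric integer field $c_0$ whose fluxes are at most $m$ in absolute value, then
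\[
\mu(y):=\int_0^\infty ae^{-at}\,\PP(X_t=y)\,dt\ge\delta\qquad\text{for every vertex }y .
\]
\end{lemma}

\begin{proof}
For $f=W^{2}$ or $f=W^{-2}$ we have $|f(k\pm1)-f(k)|\le Cf(k)/(1+|k|)$. A crossing number equal to $k$ changes at rate at most $1+|k|$. By Gronwall's lemma, $\EE f(c_t(e))\le e^{Ct}f(c_0(e))$. For $e=(x,y)$ put
\[
q(e)=\int_0^\infty ae^{-at}\,\EE\big[W(c_t(e));X_t=x\big]\,dt .
\]
For $a\ge2C$, two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:q}
\tfrac12W(c_0(e))\,\mu(x)^2\le q(e)\le2W(c_0(e))\,\mu(x)^{1/2}.
\end{equation}

Let $S$ be a proper subset of the vertex set $V$ containing $X_0$. Dynkin's formula for the indicator of $S^c$ gives
\[
a\mu(S^c)=\sum_{(x,y)\in\partial S}\big(q(x,y)-q(y,x)\big).
\]
Let $k$ be the maximum of $c_0$ on $\partial S$. The bound on the flux gives $k\ge-m$, and $-c_0(e)\le m+|\partial S|\max\{k,0\}$ for $e\in\partial S$. Hence $W(k)\ge c$ and $W(-c_0(e))\le CW(k)$ on $\partial S$, where constants may now depend on $m$ and $a$. By \eqref{eq:q},
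\[
W(k)\min_{x\in S}\mu(x)^2\le2a\mu(S^c)+CW(k)\mu(S^c)^{1/2}.
\]
So some $y\notin S$ has $\mu(y)\ge c\min_{x\in S}\mu(x)^4$. Starting from $S=\{X_0\}$ and adding one vertex at a time, we obtain $\mu(y)\ge c\mu(X_0)^{N}$ for all $y$, where $N=4^{|V|}$.

Finally, choose $x$ with $\mu(x)\ge1/|V|$, and let $\sigma$ be its hitting time. At time $\sigma$ the fluxes are at most $m+1$ in absolute value. Write $\mu_\sigma$ for the measure $\mu$ of the process started from the state at that time. The strong Markov property and Jensen's inequality give
\[
\mu(y)\ge\EE\big[e^{-a\sigma}\mu_\sigma(y)\big]\ge c\,\EE\big[(e^{-a\sigma}\mu_\sigma(x))^{N}\big]\ge c\,\mu(x)^{N}.\qedhere
\]
\end{proof}

By the lemma there is a fixed $H$ such that $\EE T_H(x)$ is bounded below, uniformly over the states that the walk can reach. By Azuma's inequality there is then $v>0$ such that, from any of these states,
\begin{equation}\label{eq:clock}
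\PP\big(T_t(x)\ge vt-u\text{ for all }t\big)\ge1-Ce^{-cu}.
\end{equation}

\subsection{The orientation}
Let $e=(x,y)$, and start from a reachable state with $c_0(e)=k$ large. Represent the jumps across $e$ in the two directions by time changes of unit Poisson processes $N^+$ and $N^-$. Until $c(e)$ falls below $k/2$, there are by time $t$ at least $N^+(T_t(x))$ forward jumps and at most $N^-((k/2)^{-\gamma}t)$ backward jumps. With probability tending to one as $k\to\infty$, uniformly in the state, we have for all $t$
\[
T_t(x)\ge vt-\tfrac k8,\qquad N^+(t)\ge\tfrac t2-\tfrac k8,\qquad N^-\big((k/2)^{-\gamma}t\big)\le\tfrac{vt}4+\tfrac k8 .
\]
On this event $c_t(e)\ge\frac{11k}{16}+\frac{vt}4$ for all $t$. In other words, a large crossing number tends to infinity with probability close to one.

Fix $k$ so that this probability is at least $\frac12$ from level $k$ upwards, and consider a state with $|c(e)|<k$. Until it next crosses $\{x,y\}$, the walk moves as the Ant RW on the graph with that edge removed. This graph is connected, and its fluxes are at most $k+1$ in absolute value. The removed edge is crossed at rate at most $W(k)$, and at rate at least $W(-k)$ when the walk is at $x$. By Lemma~\ref{lem:harnack} with $a\ge W(k)$, the next crossing occurs and goes from $x$ to $y$ with probability at least $W(-k)\delta/a$. We repeat this at most $2k$ times. It follows that the conditional probability of $|c_t(e)|\to\infty$ is bounded below in every reachable state. By L\'evy's zero--one law, this event is almost sure.

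Since the fluxes are bounded, every cut contains edges of $\mc O$ in both directions. So $\mc O$ is strongly connected. Conversely, any strongly connected orientation contains a closed directed path from $X_0$ that uses all the edges. With positive probability the walk begins with $k$ turns around this path. For large $k$, all the edges then keep their direction with probability at least $\frac12$. This proves a).

\subsection{The limiting current}
Let $\Phi(k)=\sum_{0\le j<k}1/W(j)$, which is zero for $k\le0$. Fix $(x,y)$ and write $c_t=c_t(x,y)$. Then
\[
\Phi(c_t)=M_t+\int_0^t\mathbf 1_{\{c_s\ge0\}}\,dT_s(x)-\int_0^t\mathbf 1_{\{c_s\ge1\}}\frac{W(-c_s)}{W(c_s-1)}\,dT_s(y),
\]
where $M$ is a martingale. Both $\langle M\rangle_t$ and the last integral are at most $A_t=\int_0^t\mathbf 1_{\{c_s\ge0\}}W(c_s)^{-1}ds$. If $(x,y)\in\mc O$, then $A_t=o(t)$, so that
\[
\Phi(c_t(x,y))=T_t(x)+o(t),
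\]
while $\liminf T_t(x)/t\ge v$ by \eqref{eq:clock}.

If $\gamma<1$, we get $c_t(x,y)\sim((1-\gamma)T_t(x))^{1/(1-\gamma)}$, which does not depend on $y$. If $\gamma=1$, then $c_t(x,y)$ grows exponentially, so $A_\infty<\infty$ and $\log c_t(x,y)-T_t(x)$ converges. In both cases the share of $(x,y)$ in the crossing numbers of the edges of $\mc O$ leaving $x$ tends to a limit $p(x,y)>0$. For $\gamma<1$ these shares are equal.

Jumps against $\mc O$ eventually have bounded rates, whereas $c_t(e)/t\to\infty$ for $e\in\mc O$. So the total number of jumps is asymptotic to $\sum_{e\in\mc O}c_t(e)$. In discrete time, every limit point of $c_n/n$ is therefore a flow on $\mc O$ with zero divergence and total mass one, of the form $\nu(x)p(x,y)$. This forces $\nu$ to be the unique stationary law of $p$.

Finally, let $\gamma=1$. The rates of the jumps against $\mc O$ are integrable, so there are finitely many such jumps. Fix an orientation, and a history after which all its edges have positive crossing numbers. A continuation that respects the orientation is at most as likely for the Ant RW as for the walk driven by independent P\'olya urns on the outgoing edges of the vertices. So, on the event that the orientation is respected from then on, the law of $p$ is dominated by a product of Dirichlet laws. A countable union over histories shows that $p$ has a density. \qed

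\begin{thebibliography}{99}

\bibitem{CT} A. Collevecchio and P. Tarr\`es, \emph{Transience and diffusion for once-reinforced random walk on periodic lattices}, arXiv:2612.32408.

\bibitem{CoT} C. Cotar and D. Thacker, \emph{Edge- and vertex-reinforced random walks with super-linear reinforcement on infinite graphs}, Ann. Probab. \textbf{45} (2017), 2655--2706.

\bibitem{Davis} B. Davis, \emph{Reinforced random walk}, Probab. Theory Related Fields \textbf{84} (1990), 203--229.

\bibitem{DST} M. Disertori, C. Sabot and P. Tarr\`es, \emph{Transience of edge-reinforced random walk}, Comm. Math. Phys. \textbf{339} (2015), 121--148.

\bibitem{EK} D. Elboim and G. Kozma, \emph{Once-reinforced random walk in high dimensions}, arXiv:2601.17972.

\bibitem{ES} D. Elboim and A. Sly, \emph{Infinite cycles in the interchange process in five dimensions}, arXiv:2211.17023.

\bibitem{EFR} D. Erhard, T. Franco and G. Reis, \emph{The directed edge reinforced random walk: the Ant Mill phenomenon}, J. Stat. Phys. \textbf{190} (2023), Paper No. 18; arXiv:1911.07295.

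\bibitem{ER} D. Erhard and G. Reis, \emph{Stochastic processes with competing reinforcements}, Ann. Appl. Probab. \textbf{34} (2024), 4513--4553; arXiv:2105.00880.

\bibitem{Robbins} H. E. Robbins, \emph{A theorem on graphs, with an application to a problem of traffic control}, Amer. Math. Monthly \textbf{46} (1939), 281--283.

\bibitem{Sabot} C. Sabot, \emph{Random walks in random Dirichlet environment are transient in dimension $d\ge3$}, Probab. Theory Related Fields \textbf{151} (2011), 297--317.

\bibitem{Slade} G. Slade, \emph{The lace expansion and its applications}, Lecture Notes in Math. 1879, Springer, 2006.

\end{thebibliography}

\end{document}
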